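\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wt}{\mathrm{wt}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{\bfseries Jucys-Murphy elements, $\beta$-Plancherel measures,\\ and the central limit theorem for lattice log-gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the central limit theorem for linear statistics of the log-gas
$\prod_{i<j}|x_i-x_j|^\beta$ on the integers, for every $\beta>0$.
The potential is general, and voids, saturated regions and several bands are allowed.
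The main hypothesis is that the equilibrium density has only isolated critical points in the bands.
The proof uses no loop equations and no exact formulas.
As an application, we extend Kerov's central limit theorem for symmetric functions in
Jucys-Murphy elements, known for Plancherel and Jack measures, to the Poissonized measure given by
an arbitrary positive power of the dimension.

\noindent
\emph{2020 Mathematics Subject Classification:} 60F05, 60B20, 82B20, 05E10.
\end{abstract}

\section{Introduction}

For a partition $\lambda$ of $n$, write $f^\lambda$ for the dimension of the corresponding
irreducible representation of $S_n$, and $c(\square)=j-i$ for the content of a box $\square=(i,j)$.
Let $J_1,\dots,J_n$ be the Jucys-Murphy elements and $\varphi$ a polynomial.
By a theorem of Jucys \cite{Jucys}, the element $\varphi(J_1)+\dots+\varphi(J_n)$ acts in this
representation as the scalar $\sum_{\square\in\lambda}\varphi(c(\square))$.
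Kerov's central limit theorem \cite{IO} says that these scalars are asymptotically Gaussian under
the Plancherel measure.
Matsumoto \cite{Mat} considered averages of symmetric functions of contents under the Jack measure,
whose case $\alpha=2$ governs orthogonal matrix integrals, and showed that they are polynomials in $n$.
Do{\l}\k{e}ga and F\'eray \cite{DF} later proved Kerov's theorem for all Jack measures.

These results rest on the algebra of Schur and Jack polynomials.
One would like to know whether the Gaussian fluctuations survive when this algebra is removed.
The basic example is the $\beta$-Plancherel measure of Baik and Rains \cite{BR}, which we take in the Poissonized form
\begin{equation}\label{eq:Planch}
\PP_\tau(\lambda)\ \propto\ \Bigl(\frac{\tau^{|\lambda|}f^\lambda}{|\lambda|!}\Bigr)^{\beta},
\qquad \tau,\beta>0 .
\end{equation}
In the coordinates $\lambda_i-i$, it is an instance of the \emph{lattice log-gas}
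\begin{equation}\label{eq:gas}
\PP_N(x_1,\dots,x_{n_N})\ \propto\ \prod_{i<j}|x_i-x_j|^\beta\prod_i e^{-\beta U_N(x_i)},
\qquad x_i\in\{0,1,\dots,N-1\},
\end{equation}
where $U_N(x)\approx NV(x/N)$.
The question then concerns the linear statistics $S_N(F)=\sum_iF(x_i/N)$.

For particles on the real line, the central limit theorem is due to Johansson \cite{Joh};
for several bands see \cite{Shc,BG}.
For \eqref{eq:gas}, the law of large numbers holds for all $\beta$ \cite{Feral}.
As far as we know, the fluctuations have been determined only in exactly solvable cases,
such as determinantal ensembles with $\beta=2$ \cite{BD,BGG} and the Gelfand measure with $\beta=1$ \cite{Mel}.
Borodin, Gorin and Guionnet \cite{BGG} reached general $\beta$ by changing the model.
They replace $|x_i-x_j|^\beta$ by the ratio of Gamma functions that comes from Jack polynomials,
and put each particle on its own shifted lattice.
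The new model satisfies Nekrasov's loop equations.
The recent monograph \cite{BoGG}, which treats several bands, is built on the same equations.
No such equations are known for \eqref{eq:gas} with general $\beta$.

Our main result, Theorem \ref{thm:CLT}, is the central limit theorem for \eqref{eq:gas} at every $\beta>0$.
Let $\rho$ be the equilibrium density, and suppose first that $0<\rho<1$ on a single interval $(a,b)$.
Under the assumptions of Subsection \ref{subsec:gas}, the variable $S_N(F)-\EE S_N(F)$ converges to a
Gaussian of variance
\begin{equation}\label{eq:var}
\frac1{2\beta}\sum_{k\ge1}kF_k^2,\qquad\text{where}\quad
F\Bigl(\frac{a+b}2+\frac{b-a}2\cos\vartheta\Bigr)=\sum_{k\ge0}F_k\cos k\vartheta .
\end{equation}
This is the variance of the continuous gas. Thus the lattice has no effect on it, however low the temperature is.
With several bands, an independent discrete Gaussian is added.
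We also prove that $S_N(F)$ has fluctuations of order one for a completely arbitrary potential (Theorem \ref{thm:conc}).

We assume that the critical points of $\rho$ are isolated.
Some condition of this kind should be necessary, since a gas of constant density $1/2$ is expected to crystallize for large $\beta$.
Indeed, the closely related discrete Gaussian chain with inverse-square interaction is localized at low temperature \cite{FZ}.
For that chain, Garban \cite{Gar} proved that the integers are invisible at high temperature.

In the continuous case one can shift the height function of the gas by a smooth change of variables; see for example \cite{BLS}.
Our substitute is the following.
Regard a configuration as a word in $0$ and $1$.
Near a point where $\rho$ is rational, we can insert or delete a word of the same density without creating any charge.
Between two such points the configuration is translated, so its height function changes by $l-m\rho$ with $l,m\in\bZ$.
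We show that the logarithm of the partition function is asymptotically affine along such shifts.
One inequality adapts Kesten's proof of the ratio limit theorem for self-avoiding walks \cite{Kes}.
The other comes from exchanging long words between two copies of the gas.
The shifts form only a countable group. However, Farey fractions provide enough small elements in it to force a Gaussian limit.

Section 2 fixes the notation.
Section 3 states the theorems and proves the concentration inequality.
Section 4 gives a rigidity estimate, and Section 5 studies insertions and deletions.
In Section 6 we prove the central limit theorem.
Section 7 treats \eqref{eq:Planch} and lists the questions that we leave open.

\section{Preparations}

\subsection{The gas and its equilibrium density}\label{subsec:gas}

Fix $\beta>0$. A \emph{configuration} is a word $\eta\in\{0,1\}^{\{0,\dots,N-1\}}$ with $n_N$ ones,
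which stand at the positions $x_i$. Its probability is \eqref{eq:gas}.

Let $V:[0,1]\to\bR$ be continuous, $\rho:[0,1]\to[0,1]$ measurable, and $c_0\in\bR$. Define the continuous function
$$
\zeta(t)=V(t)-\int_0^1\log|t-t'|\,\rho(t')\,dt'-c_0 .
$$
Let $\Sigma\subset(0,1)$ be a union of $s\ge1$ open intervals with disjoint closures, called \emph{bands}.
The $s-1$ intervals between them are the \emph{gaps}. We assume the following.
\begin{itemize}
\item[(A1)] $n_N=N\int\rho+O(1)$, and $U_N(x)=NV(t)+O(\log N)$ uniformly for $x\le Nt\le x+1$.
For $x/N$ in any compact subset of $\Sigma$, the second differences of $U_N(x)-NV(x/N)$ are $O(N^{-2}\log N)$.
\item[(A2)] $\zeta\ge0$ where $\rho<1$, and $\zeta\le0$ where $\rho>0$.
We have $0<\rho<1$ on $\Sigma$, and $\zeta\ne0$ outside $\overline\Sigma$.
\item[(A3)] $\rho$ is of class $C^2$ on $\Sigma$, and the zeros of $\rho'$ are isolated in $\Sigma$.
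\end{itemize}
The sign conditions in (A2) are the variational equations for the equilibrium density under the constraint $\rho\le1$.
If $V$ is real analytic on $\Sigma$, then so is $\rho$, and (A3) only says that $\rho$ is not constant on any band.

\subsection{Logarithmic energy}

Fix $1<p<2$, with conjugate exponent $p'$.
Let $W$ be the space of compactly supported, absolutely continuous functions $\theta$ on $\bR$ whose
derivative lies in $L^p$ and vanishes outside $\Sigma$. Its norm is $\|\theta'\|_p$.
Each $\theta\in W$ is constant on the gaps, and $W_0$ denotes the subspace where these constants are zero. Put
$$
F_\theta(t)=-\int\log|t-t'|\,\theta'(t')\,dt',\qquad
\cE(\theta,\phi)=\int F_\theta\,d\phi,\qquad \cE(\theta)=\cE(\theta,\theta).
$$
Then $\cE(\theta)=\frac12\iint\bigl(\frac{\theta(t)-\theta(t')}{t-t'}\bigr)^2dt\,dt'$ is the squared $H^{1/2}$ norm.
We use three classical facts.
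\begin{itemize}
\item[(E1)] $\cE$ is a continuous inner product on $W$. We have $\|F_\theta'\|_p\le C\|\theta'\|_p$ (M.~Riesz),
$\|\theta\|_{p'}^2\le C\cE(\theta)$, and $\cE(\theta)\le C\|\theta\|_2\|\theta'\|_2$.
\item[(E2)] Points have zero capacity: a Lipschitz function supported in a compact interval $I$ is an $\cE$-limit
of smooth functions supported in $I$ and vanishing near any prescribed finite set.
\item[(E3)] For each $F\in C^\infty[0,1]$ there is $\theta\in W$ such that $F-F_\theta$ is constant on $\Sigma$.
This is the inversion of the Hilbert transform on a union of intervals \cite{Mus};
$\theta'$ has at most inverse square root singularities at the endpoints.
\end{itemize}
Let $W_1$ consist of those $\theta\in W$ for which $F_\theta$ is constant on each band.
It is $\cE$-orthogonal to $W_0$, and (E3) gives $W=W_0\oplus W_1$.
For $v\in\bR^{s-1}$, let $\theta_v\in W_1$ be the element equal to $v_i$ on the $i$-th gap. Finally, put
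$$
\sigma^2(F)=\sup_{\theta\in W_0}\Bigl(2\int F\,d\theta-\cE(\theta)\Bigr).
$$
By (E1), $\sigma$ is a seminorm with $\sigma(F)\le C\|F'\|_p$.
If $\theta\in W_0$ and $F-F_\theta$ is constant on each band, then $\sigma^2(F)=\cE(\theta)$.
When $s=1$, the function $\theta=\sin k\vartheta$ has $F_\theta=-\pi\cos k\vartheta$ on the band and $\cE(\theta)=\pi^2k/2$.
Hence $\sigma^2(F)/\beta$ equals \eqref{eq:var} in that case.

\subsection{Height functions}

Write $\nabla u(x)=u(x+1)-u(x)$. Let $g(x)=-\log|x|$ for $x\ne0$, and $g(0)=1+\log2$.
For a finitely supported function $u$ on $\bZ$, summation by parts gives
\begin{equation}\label{eq:Q}
Q(u):=\sum_{x,y}g(x-y)\nabla u(x)\nabla u(y)=\sum_{x<y}J(y-x)\bigl(u(x)-u(y)\bigr)^2,
\end{equation}
where $J(1)=1$ and $J(x)=-\log(1-x^{-2})$ for $x\ge2$.
Note that $x^{-2}\le J(x)\le2x^{-2}$ and $\nabla J(x)=O(x^{-3})$.
Suppose that $u$ and $e$ are supported in $[0,N]$.
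Then $|\sum_yg(x-y)\nabla u(y)|\le C\|u\|_\infty\log N$, and therefore
\begin{equation}\label{eq:pert}
|Q(u+e)-Q(u)|\le C\|\nabla e\|_1\bigl(\|u\|_\infty+\|\nabla e\|_1\bigr)\log N .
\end{equation}
Moreover, for every $z$,
\begin{equation}\label{eq:cut}
\text{the pairs $x\le z\le y$ contribute at most $C\|u\|_\infty^2\log N$ to \eqref{eq:Q}.}
\end{equation}

The \emph{height function} of $\eta$ is $h(x)=\sum_{y<x}\eta_y$.
Fix $\chi\in C_c^\infty(\Sigma)$ with integral $1$.
Put $\rho_N=\rho+\delta_N\chi/N$, where $\delta_N=O(1)$ is chosen so that $N\int\rho_N=n_N$,
and extend $\rho_N$ by zero outside $[0,1]$. Define
$$
H(x)=\int_0^x\rho_N(t/N)\,dt,\qquad \xi(x)=U_N(x)+\sum_yg(x-y)\nabla H(y)-\mathrm{const}.
$$
For $\theta\in W$, write $\theta_N(x)=\theta(x/N)$ and $u=h-H-\theta_N$. Then $u$ is supported in $[0,N]$, and we set
\begin{equation}\label{eq:wt}
\wt_\theta(\eta)=\exp\Bigl(-\frac\beta2Q(u)-\beta\sum_x\xi(x)\nabla u(x)\Bigr),\qquad
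Z(\theta)=\sum_\eta\wt_\theta(\eta).
\end{equation}
Expanding the square shows that $\PP_N=\wt_0/Z(0)$. We call $\nabla u(x)$ the \emph{charge} of the letter $\eta_x$.

\begin{lem}\label{lem:xi}
For a suitable choice of the constant, $\xi(x)=N\zeta(t)+O(\log N)$ whenever $x\le Nt\le x+1$.
For $x/N$ in a compact subset of $\Sigma$, we have $\nabla^i\xi(x)=O(N^{-i}\log N)$ for $i=0,1,2$.
\end{lem}

\begin{proof}
The kernel $\kappa(x,t)=g(x-\lfloor t\rfloor)+\log|x-t|$ satisfies
\begin{equation}\label{eq:kappa}
\kappa(x+1,t+1)=\kappa(x,t),\qquad \int_y^{y+1}|\kappa(x,t)|\,dt\le\frac C{1+|x-y|}.
\end{equation}
Up to a constant, $\xi(x)$ equals
$$
N\zeta(x/N)+\bigl(U_N(x)-NV(x/N)\bigr)-\delta_N\int\log|x/N-t|\,\chi(t)\,dt+\int\kappa(x,t)\rho_N(t/N)\,dt .
$$
The first claim follows, because $N\zeta$ varies by $O(\log N)$ on intervals of length $1/N$.
Since $\zeta=0$ on $\Sigma$, it includes the case $i=0$.

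For $i=2$, only the last term needs attention.
Split $\rho_N$ into a $C^2$ function with compact support in $\Sigma$ and a function vanishing near the given compact set.
For the first part, use \eqref{eq:kappa} to move the differences onto the density.
On the support of the second part, $\nabla_x^2\kappa=O(N^{-3})$.
The case $i=1$ follows by interpolation.
\end{proof}

\section{Fluctuations of linear statistics}

\subsection{Main theorems}

A \emph{test function} is an absolutely continuous function $F$ on $[0,1]$ with $F'\in L^p$.
Put $Y_N(F)=S_N(F)-\EE S_N(F)$. The first theorem needs none of (A1)--(A3).

\begin{thm}\label{thm:conc}
There is a constant $C_p$, depending only on $p$, such that for all $\beta$, $N$, $n_N$, $U_N$ and all test functions $F$,
$$
\log\EE e^{Y_N(F)}\le C_p\bigl(\|F'\|_p+\beta^{-1}\|F'\|_p^2\bigr).
$$
\end{thm}

Choose an interior point in each gap.
Let $v_N\in\bZ^{s-1}$ record, for each of these points, the number of $x_i/N$ to its left.
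When $s=1$, the vector $v_N$ and the function $\theta_{v_N}$ are zero.

\begin{thm}\label{thm:CLT}
Let $\beta>0$, assume {\rm(A1)--(A3)}, and let $F$ be a test function.
Put $G_N=S_N(F)-\int F\,d\theta_{v_N}$. Then the following hold as $N\to\infty$.
\begin{enumerate}
\item $G_N-\EE G_N$ converges, in distribution and with all moments, to a centered Gaussian of variance $\sigma^2(F)/\beta$.
\item The pairs $(G_N-\EE G_N,\,v_N-\EE v_N)$ are tight, and the two components are independent in every subsequential limit.
\item There are $c_N\in\bR^{s-1}$ such that the law of $v_N$ is within total variation distance $o(1)$ of the
probability measure on $\bZ^{s-1}$ proportional to $\exp\bigl(-\frac\beta2\cE(\theta_{v-c_N})\bigr)$.
\end{enumerate}
\end{thm}

Joint convergence for several test functions follows by linearity.
Define polynomials $\varphi_k$ by $\varphi_k(2\cos\vartheta)=\sin k\vartheta/\sin\vartheta$.

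\begin{cor}\label{cor:Kerov}
Let $\beta>0$, and let $\lambda$ have the law \eqref{eq:Planch}. As $\tau\to\infty$, the variables
$$
\frac1\tau\sum_{\square\in\lambda}\varphi_k\Bigl(\frac{c(\square)}\tau\Bigr),\qquad k=1,2,\dots,
$$
centered by their means, converge in finite-dimensional distributions to independent Gaussians of variances $2/(\beta k)$.
\end{cor}

\subsection{Proof of Theorem \ref{thm:conc}}

We use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{KL}; see also \cite{HKS}.
It states that if $f_1,\dots,f_4:\bZ^d\to[0,\infty)$ satisfy
$$
f_1(h)f_2(h')\le f_3\bigl(\lfloor\tfrac{h+h'}2\rfloor\bigr)f_4\bigl(\lceil\tfrac{h+h'}2\rceil\bigr)
\qquad(h,h'\in\bZ^d),
$$
with rounding in each coordinate, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

Let $h,h'$ be height functions, and let $h^-,h^+$ be the two roundings of their average.
These have increments in $\{0,1\}$ and the correct boundary values, so they are height functions too.
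We have $h^-+h^+=h+h'$, and $h^+-h^-\in\{0,1\}$ is the parity of $D=h-h'$.
For any $U_N$, the measure $\PP_N$ has the form \eqref{eq:wt}, with $H$ any fixed height function.
The parallelogram law therefore gives
$$
\PP_N(h)\PP_N(h')=e^{-\beta\Psi/4}\,\PP_N(h^-)\PP_N(h^+),\qquad \Psi=Q(D)-Q(h^+-h^-).
$$
By \eqref{eq:Q},
$$
\Psi\ge\sum_{x<y}\frac{\max\{(D(x)-D(y))^2-1,\,0\}}{(x-y)^2}.
$$
Hence $|I|^{-2}\sum_{x,y\in I}(D(x)-D(y))^2\le1+2\Psi$ for every interval $I\subset\bZ$.
So the function $t\mapsto D(\lceil Nt\rceil)$ has BMO norm at most $C\sqrt{1+\Psi}$.
It vanishes outside $[0,1]$, and the John--Nirenberg inequality bounds its $L^{p'}$ norm by $C_p\sqrt{1+\Psi}$.
Summing by parts, we obtain
\begin{align*}
S_N(F)(h)-S_N(F)(h')&=-\int_0^1D(\lceil Nt\rceil)F'(t)\,dt\\
&\le\frac{\beta\Psi}4+C_p\bigl(\|F'\|_p+\beta^{-1}\|F'\|_p^2\bigr).
\end{align*}
Call the last term $A$, and take $f_1=e^{S_N(F)}\PP_N$, $f_2=e^{-S_N(F)}\PP_N$, $f_3=e^A\PP_N$, $f_4=\PP_N$.
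We get $\EE e^{Y_N(F)}\,\EE e^{-Y_N(F)}\le e^A$. The second factor is at least $1$ by Jensen's inequality. \qed

\section{Rigidity}

From now on we assume (A1)--(A3), and $N$ is large. Put $M=(\log N)^4$.
A configuration is \emph{rigid for $\theta$} if $\|h-H-\theta_N\|_\infty\le M$.
The next proof follows a classical argument for Fekete points.

\begin{lem}\label{lem:rigid}
Let $\theta\in W$, possibly depending on $N$, be such that $\theta'$ is supported in a fixed compact subset of
$\Sigma$ and $\|\theta'\|_\infty\le\sqrt N$.
Under $\wt_\theta/Z(\theta)$, the following hold with probability at least $1-N^2e^{-(\log N)^2}$.
\begin{enumerate}
\item The configuration is rigid for $\theta$.
\item $\eta_x=0$ if $N\zeta(x/N)>M$, and $\eta_x=1$ if $N\zeta(x/N)<-M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi(x)=\sum_yg(x-y)\nabla u(y)+\xi(x)$.
Moving a particle from $x$ to an empty site $y$ multiplies the weight by $\exp(\beta\Phi(x)-\beta\Phi(y)+O(\log N))$.
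For fixed $x,y$ this operation is injective, so the factor exceeds $e^{(\log N)^2}$ with probability at most $e^{-(\log N)^2}$.
Thus, with the stated probability,
\begin{equation}\label{eq:Phi}
\Phi(x)\le\Phi(y)+C(\log N)^2\qquad\text{whenever $\eta_x=1$ and $\eta_y=0$.}
\end{equation}

Let $\nu$ be the signed measure on $[0,N]$ with density $\eta_{\lfloor t\rfloor}-\rho_N(t/N)-\theta'(t/N)/N$.
Its total mass is zero, so $\phi(z)=-\int\log|z-t|\,d\nu(t)$ is continuous on the Riemann sphere and vanishes at infinity.
By Lemma \ref{lem:xi},
$$
\Phi(x)=\phi(t)+N\zeta(t/N)+O(\log N)\qquad(x\le t\le x+1).
$$
The function $\phi$ is subharmonic off the support of $\nu^+$, so it attains its maximum at a point $t$ of that support.
This point lies in a cell $[x,x+1]$ with $\eta_x=1$, and $\zeta(t/N)\ge0$ by (A2).
Likewise, the minimum is attained in an empty cell at a point where $\zeta\le0$.
Now \eqref{eq:Phi} gives $\|\phi\|_\infty\le C(\log N)^2$.

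In the upper half-plane, $f(z)=-\int\log(z-t)\,d\nu(t)$ has real part $\phi$.
Hence $|f'(z)|\le C(\log N)^2/\operatorname{Im}z$.
For an integer $x\in[0,N]$ we have $\operatorname{Im}f(x+i0)=\pi u(x)$.
Since the density of $\nu$ is bounded, $\operatorname{Im}f(x+i)=\pi u(x)+O(\log N)$ and $\operatorname{Im}f(x+iN^2)=O(1)$.
Integrating $f'$ between these two points gives $u(x)=O((\log N)^3)$, which proves part 1.

By part 1, each band contains both occupied and empty sites, and there $\Phi=O((\log N)^2)$.
Comparison with these sites in \eqref{eq:Phi} proves part 2.
\end{proof}

\section{Insertion and deletion of words}

\subsection{A group of shifts}

Let $\cG\subset W$ be the additive group of continuous functions $\psi$ of the following form.
There are points $t_1<\dots<t_r$ in $\Sigma$ and integers $l_j,m_j$ such that, with $t_0=0$ and $t_{r+1}=1$,
$$
\psi=l_j-m_j\rho\quad\text{on }[t_j,t_{j+1}]\qquad(0\le j\le r).
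$$
Here $l_0=m_0=l_r=m_r=0$, and $m_j=0$ unless $[t_j,t_{j+1}]\subset\Sigma$.
Write $\bR\cG$ for the real span of $\cG$. The aim of this section is the following statement.

\begin{prop}\label{prop:key}
For $\theta\in\bR\cG$ and $\psi\in\cG$,
$$
\lim_{N\to\infty}\frac{Z(\theta+\psi)\,Z(\theta-\psi)}{Z(\theta)^2}=1 .
$$
\end{prop}

Fix $\theta$ and $\psi\ne0$; constants may depend on them.
Put $q_j=m_j-m_{j-1}$ and $\rho_j=\rho(t_j)$.
Continuity of $\psi$ means that $q_j\rho_j=l_j-l_{j-1}$.
After discarding superfluous points, we may assume $q_j\neq0$. We have
\begin{equation}\label{eq:neutral}
q_j\rho_j\in\bZ,\qquad\sum_jq_j=\sum_jq_j\rho_j=0 .
\end{equation}
We use the parameters
$$
K=\lfloor N^{1/22}\rfloor,\qquad \ell=\lfloor N^{1/10}\rfloor,\qquad w=\lfloor N^{3/10}\rfloor,\qquad\varepsilon_N=N^{-1/11}.
$$
For an integer $|k|\le K$, the subscript $k$ refers to $\theta+k\psi$.
Thus we write $\wt_k$, $Z_k$, $H_k=H+\theta_N+k\psi_N$, and speak of $k$-rigid configurations.
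Lemma \ref{lem:rigid} applies to all these $k$.

Let $\Sigma_0\subset\Sigma$ be a finite union of compact intervals whose interior contains the supports of $\theta'$ and $\psi'$.
Since $\psi'=-m_j\rho'$ on $(t_j,t_{j+1})$, Taylor's formula gives
\begin{equation}\label{eq:shift}
\nabla H_{k'}\bigl(x+(k'-k)m_j\bigr)-\nabla H_k(x)=O(K^2/N^2)\qquad(Nt_j\le x\le Nt_{j+1}),
\end{equation}
except for $O(K)$ sites near the break points of $\theta$ and $\psi$. We also have
\begin{equation}\label{eq:crude}
\begin{aligned}
\nabla H_{k'}(x')-\nabla H_k(x)&=O(K/N)&&(x\in N\Sigma_0,\ x'-x=O(K)),\\
\nabla H_k(x)-\rho_j&=O(w/N)&&(|x-Nt_j|\le3w).
\end{aligned}
\end{equation}

\subsection{Moves}

For each $j$, fix a word $B_j$ of length $|q_j|$ with $|q_j|\rho_j$ ones.
Given a word $A=(A_1,\dots,A_m)$, let $v(y)=\sum_{i\le y}(A_i-\rho_j)$ and
$$
Q_j(A)=\sum_{0\le x<y\le m}J(y-x)\bigl(v(x)-v(y)\bigr)^2 .
$$
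For words $A,A'$ of length $\ell$, put $\Delta_j=Q_j(AB_jA')-Q_j(AA')$.
An \emph{insertion} replaces a subword $AA'$ by $AB_jA'$, and its \emph{rate} is $\min\{1,e^{-\beta\Delta_j/2}\}$.
A \emph{deletion} replaces $AB_jA'$ by $AA'$, and its rate is $\min\{1,e^{\beta\Delta_j/2}\}$.
In both cases the subword is called the \emph{context}, and the site just after $A$ is called the \emph{position}.

Let $I_j=\{z\in\bZ:|z-Nt_j|\le w\}$.
A \emph{forward move} performs simultaneously one operation for each $j$, at a position in $I_j$.
This operation is an insertion of $B_j$ if $q_j>0$ and a deletion of $B_j$ if $q_j<0$.
A \emph{backward move} performs the opposite operations, at positions in $I_j+m_{j-1}$.
By \eqref{eq:neutral}, both send configurations to configurations.
A forward move translates the letters between its $j$-th and $(j+1)$-st operations by $m_j$.
Hence the backward moves are exactly the inverses of the forward moves.
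The rate of a move is the product of the rates of its operations.

\begin{lem}\label{lem:balance}
Let $-K\le k<K$. Consider a forward move from $\eta$ to $\eta'$ of rate $a$, whose inverse has rate $a'$.
If $\eta$ is $k$-rigid or $\eta'$ is $(k+1)$-rigid, then
$$
a'\,\wt_{k+1}(\eta')=\bigl(1+O(\varepsilon_N)\bigr)\,a\,\wt_k(\eta).
$$
\end{lem}

\begin{proof}
Let $u=h-H_k$ and $u'=h'-H_{k+1}$.
Modify the charges of $\eta$ by giving each letter $\eta_x$ of the $j$-th context the charge $\eta_x-\rho_j$.
Then adjust the charge at site $0$ so that the total is zero again.
Let $\hat u$ be the function of partial sums of these charges.
Next apply the move to the modified charges, again using the charge ``letter minus $\rho_j$'' on inserted words,
and let $\hat u'$ be the new function of partial sums.
By \eqref{eq:shift} and \eqref{eq:crude},
$$
\|\nabla(u-\hat u)\|_1+\|\nabla(u'-\hat u')\|_1=O(w^2/N).
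$$
Each $B_j$ has total charge zero.
So the values of $\hat u'$ are the translated values of $\hat u$, apart from $O(1)$ inserted or deleted values.
In particular, all four functions are $O(M)$.
By \eqref{eq:pert}, we may replace $u,u'$ by $\hat u,\hat u'$ in $Q$, with an error $O(\varepsilon_N)$.

We compare $Q(\hat u')$ with $Q(\hat u)$ pair by pair, using \eqref{eq:Q}.
\begin{itemize}
\item The pairs lying in the $j$-th context, with its endpoints included, contribute exactly $\operatorname{sgn}(q_j)\Delta_j$ to the difference.
\item Any other pair that involves an inserted or deleted value has length at least $\ell$.
These pairs contribute $O(M^2\sum_{d\ge\ell}d^{-2})$.
\item Each remaining pair keeps its two values. Its length changes by $O(1)$, and only if it straddles the position of an operation.
In that case its length $d$ is at least $\ell$, and there are $O(d)$ such pairs of length $d$.
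They contribute $O(M^2\sum_{d\ge\ell}d\cdot d^{-3})$.
\end{itemize}
Therefore $Q(u')-Q(u)=\sum_j\operatorname{sgn}(q_j)\Delta_j+O(\varepsilon_N)$.

The linear term in \eqref{eq:wt} changes by $-\sum_x\nabla\xi(x-1)(u'(x)-u(x))$.
Outside $N\Sigma_0$ we have $u'=u$.
On the $j$-th translated piece we have $u'(x+m_j)=u(x)+O(w^2/N)$.
By Lemma \ref{lem:xi}, the change is $O((M+w^2)N^{-1}\log N)$.
The claim follows, since $a/a'=\exp(-\frac\beta2\sum_j\operatorname{sgn}(q_j)\Delta_j)$.
\end{proof}

Let $f_j(\eta)$ be the sum of the rates of all possible $j$-th operations in a forward move from $\eta$.
Define $b_j(\eta)$ in the same way for backward moves.
Each rate is at most $1$ and depends only on its context. Hence
\begin{equation}\label{eq:stable}
\text{a move, or a change of $O(1)$ letters, alters $f_j$ and $b_j$ by $O(\ell)$.}
\end{equation}
We call $\eta$ \emph{$k$-good} if it is $k$-rigid and all the numbers $f_j(\eta)$, $b_j(\eta)$ are at least $N^{1/5}$.

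\begin{lem}\label{lem:good}
Under $\wt_k/Z_k$, the configuration is $k$-good with probability $1-O(\varepsilon_N)$, uniformly for $|k|\le K$.
\end{lem}

\begin{proof}
Fix $j$, and let $I$ be either $I_j$ or $I_j+m_{j-1}$.
Put $I'=\{z\in\bZ:|z-Nt_j|\le2w\}$ and $u=h-H_k$.
Let $Q_{I'}(u)$ be the part of the second sum in \eqref{eq:Q} with $x,y\in I'$.

First we bound $Q_{I'}(u)$.
Given a $k$-rigid $\eta$, replace $h$ on $I'$ by the integer part of its linear interpolation between the endpoints of $I'$.
This gives a configuration. By \eqref{eq:crude}, its function $u$ is within $O(1)$ of the linear interpolation of the old one.
So the new value of $Q_{I'}$ is $O(w+M^2)$.
The rest of the exponent in \eqref{eq:wt} changes by $O(M^2\log N)$, by \eqref{eq:cut} and Lemma \ref{lem:xi}.
The weight is thus multiplied by at least $\exp(\frac\beta2Q_{I'}(u)-Cw)$, and the replacement is at most $2^{4w+1}$-to-one.
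It follows that, for a large constant $C_1$, the event
$$
\Omega=\{\eta\text{ is $k$-rigid and }Q_{I'}(u)\le C_1w\}
$$
has probability $1-O(1/N)$.

For $z\in I$, put
$$
D_z=\sum_{y\in I'\setminus\{z\}}\frac{(u(y)-u(z))^2}{(y-z)^2}.
$$
On $\Omega$ we have $\sum_zD_z\le2C_1w$.
So at least $w$ points $z\in I$ are \emph{regular}, meaning that $D_z\le2C_1$.

We claim that every insertion or deletion at $z$ has $|\Delta_j|\le C(1+D_z)$.
Index the function $v$ of the word $AA'$ by $-\ell,\dots,\ell$, and subtract a constant so that $v(0)=0$.
The pairs $x<0<y$ contribute at most $C\sum(v(x)^2+v(y)^2)(y-x)^{-3}$ to $|\Delta_j|$.
The only other pairs that matter involve the point $0$ or a point of the inserted word.
Hence $|\Delta_j|\le C(1+\sum_{y\ne0}v(y)^2/y^2)$, and the claim follows from \eqref{eq:crude}.
Consequently, on $\Omega$, the total rate of insertions in $I$ is at least $cw$ for some $c>0$.

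It remains to treat deletions.
Let $d(\eta)$ be their total rate in $I$, and put $\Omega'=\Omega\cap\{d<N^{1/5}\}$.
Take $\eta\in\Omega'$ and a regular point $z$.
If $L$ is a large constant, the $L$ letters starting at $z$ contain at least $|q_j|$ ones and $|q_j|$ zeros.
Indeed, otherwise $D_z\ge cL-C$, because $0<\rho_j<1$.
Rearrange these letters so that they begin with $B_j$, and call the result $\eta^z$.

This changes $u$ by $O(1)$ at $O(1)$ sites near $z$.
By the Cauchy--Schwarz inequality and rigidity, $Q(u)$ changes by $O(1+\sqrt{D_z}+M/w)$.
The linear term changes by $o(1)$, and $D_z$ stays bounded.
So $\wt_k(\eta^z)\ge c\,\wt_k(\eta)$, and $\eta^z$ admits a deletion at $z$ of rate at least $c$.
Also $d(\eta^z)\le2N^{1/5}$ by \eqref{eq:stable}.
Each pair $(\eta^z,z)$ arises from at most $2^L$ configurations $\eta$.
Summing over $\eta$ and $z$, we find
$$
w\sum_{\eta\in\Omega'}\wt_k(\eta)\le C\sum_{\eta':\,d(\eta')\le2N^{1/5}}\wt_k(\eta')\,d(\eta')\le CN^{1/5}Z_k .
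$$
Thus $\Omega'$ has probability $O(N^{-1/10})$.
\end{proof}

\subsection{Two inequalities}

\begin{lem}\label{lem:lower}
For $|k|<K$, we have $Z_{k+1}Z_{k-1}\ge(1-C\varepsilon_N)Z_k^2$.
\end{lem}

\begin{proof}
The total rates of forward and backward moves are $f=\prod_jf_j$ and $b=\prod_jb_j$.
So $Z_{k+1}$ is at least the sum of $a'\,\wt_{k+1}(\eta')/b(\eta')$ over all backward moves,
where $\eta'$ is the starting configuration and $a'$ is the rate.
Keep only the moves that end at a $k$-good $\eta$.
For these, $b(\eta')\le(1+C\varepsilon_N)b(\eta)$ by \eqref{eq:stable}.
Lemma \ref{lem:balance} then gives
$$
Z_{k+1}\ge(1-C\varepsilon_N)\sum_{\eta\ k\text{-good}}\wt_k(\eta)\frac{f(\eta)}{b(\eta)} .
$$
Exchanging forward and backward moves gives the same bound for $Z_{k-1}$, with $b/f$ in place of $f/b$.
Multiply the two bounds, and apply the Cauchy--Schwarz inequality and Lemma \ref{lem:good}.
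\end{proof}

\begin{lem}\label{lem:upper}
We have $Z_KZ_{-K}\le e^{CM^2\log N}Z_0^2$.
\end{lem}

\begin{proof}
Let $\eta$ be $K$-rigid and $\tilde\eta$ be $(-K)$-rigid. Put $u=h-H_K$ and $\tilde u=\tilde h-H_{-K}$.
For each $j$ with $q_j>0$, cut out of $\eta$ the $K|q_j|$ letters starting at $\lfloor Nt_j\rfloor$,
and insert them into $\tilde\eta$ at $\lfloor Nt_j\rfloor$.
For each $j$ with $q_j<0$, do the same from $\tilde\eta$ to $\eta$.
All positions refer to the original words.

By rigidity, the $j$-th transferred word has $K|q_j|\rho_j+O(M)$ ones.
So, by \eqref{eq:neutral}, the two new words have length $N$ and contain $n_N+O(M)$ ones.
Change $O(M)$ letters in $N\Sigma_0$ to obtain configurations $\eta'$ and $\tilde\eta'$;
rigidity guarantees that there are enough letters of each kind.
The map $(\eta,\tilde\eta)\mapsto(\eta',\tilde\eta')$ is at most $N^{CM}$-to-one.

Put $u'=h'-H_0$ and $\tilde u'=\tilde h'-H_0$.
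Between the $j$-th and $(j+1)$-st cuts, the letters of $\eta$ have moved by $-Km_j$ and those of $\tilde\eta$ by $Km_j$.
The transferred letters have moved by $O(K)$.
By \eqref{eq:shift} and \eqref{eq:crude}, the absolute changes in the charges of all letters add up to $O(K^2/N+M)=O(M)$.

Let $v,\tilde v$ be the functions obtained by letting each value $u(x)$ or $\tilde u(x)$ travel with the letter at $x$.
The differences $u'-v$ and $\tilde u'-\tilde v$ have jumps $O(M)$ at the $O(1)$ cuts, and total variation $O(M)$ elsewhere.
Two points in the same piece keep their values and their distance.
So \eqref{eq:pert} and \eqref{eq:cut} give
$$
Q(u')+Q(\tilde u')=Q(v)+Q(\tilde v)+O(M^2\log N)=Q(u)+Q(\tilde u)+O(M^2\log N).
$$
Outside $N\Sigma_0$, the charge at each site is unchanged.
Summation by parts on $N\Sigma_0$ and Lemma \ref{lem:xi} show that the linear terms change by $O(M\log N)$. Thus
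$$
\wt_K(\eta)\,\wt_{-K}(\tilde\eta)\le e^{CM^2\log N}\,\wt_0(\eta')\,\wt_0(\tilde\eta').
$$
Sum over the rigid pairs and use Lemma \ref{lem:rigid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $a_k=\log(Z_{k+1}Z_{k-1}/Z_k^2)$. The last two lemmas give $a_k\ge-C\varepsilon_N$ and
$$
\sum_{|k|<K}(K-|k|)\,a_k=\log\frac{Z_KZ_{-K}}{Z_0^2}\le CM^2\log N .
$$
Hence $-C\varepsilon_N\le a_0\le C(K\varepsilon_N+K^{-1}M^2\log N)$, and both bounds tend to zero.
\end{proof}

\section{Proof of Theorem \ref{thm:CLT}}

\subsection{Laplace transforms and lattices}

Let $\psi_1,\dots,\psi_m$ be vectors in an inner product space.
Let $d_i$ be the distance from $\psi_i$ to the span of $\psi_1,\dots,\psi_{i-1}$.
We call $\sum_id_i^4$ the \emph{cost} of the sequence.
Removing the vectors with $d_i=0$ changes neither the cost nor the span.
Part 2 of the next lemma is a form of the smoothing estimate for lattice Gaussians; compare \cite{GPV}.

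\begin{lem}\label{lem:lattice}
Let $\psi_1,\dots,\psi_m$ be a basis of a Euclidean space $\cV$, and let $\mathcal L$ be the lattice that it generates.
Suppose that $R:\cV\to\bR$ satisfies
$$
e^{R(\phi)+|\phi|^2/2}=\int_\cV e^{\langle\phi,y\rangle}\mu(dy),\qquad
R(\phi+\psi)+R(\phi-\psi)=2R(\phi)
$$
for a positive measure $\mu$ and all $\phi\in\cV$, $\psi\in\mathcal L$.
\begin{enumerate}
\item There is $c\in\cV$ such that the function $R-\langle c,\cdot\rangle$ and the measure $e^{|y-c|^2/2}\mu(dy)$ are $\mathcal L$-periodic.
\item If the cost $\varepsilon$ of the basis is below an absolute constant, then the oscillation of
$R-\langle c,\cdot\rangle$ is at most $C\varepsilon$, with $C$ absolute.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $R(0)=0$. Then $R$ is odd on $\mathcal L$.
Adding the relations for $(\phi,\psi)$ and $(\psi,\phi)$ shows that it is additive on $\mathcal L$.
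Choose $c$ so that $R_0=R-\langle c,\cdot\rangle$ vanishes on $\mathcal L$.
The function $R_0+|\cdot-\phi|^2/2$ is convex, and each $\phi$ is a convex combination of the vertices of a cell of $\mathcal L$.
So $R_0$ is bounded above.
The function $k\mapsto R_0(\phi+k\psi)$ is affine on $\bZ$, and therefore constant.

Put $\tilde\mu(dy)=e^{|y-c|^2/2}\mu(dy)$. Then
$$
e^{R_0(\phi)}=\int e^{-|y-c-\phi|^2/2}\,\tilde\mu(dy).
$$
Uniqueness for Laplace transforms shows that $\tilde\mu$ is periodic. This proves part 1.

The Fourier coefficient of $e^{R_0}$ at a point $\gamma$ of the dual lattice is $a_\gamma e^{-2\pi^2|\gamma|^2}$,
where $|a_\gamma|\le a_0$ because $\tilde\mu$ is positive.
In terms of the integers $k_i=\langle\gamma,\psi_i\rangle$, the Gram--Schmidt process gives
$|\gamma|^2=\sum_i(k_i-\varsigma_i)^2/d_i^2$, where $\varsigma_i$ depends only on $k_1,\dots,k_{i-1}$.
By Poisson summation, a Gaussian sum over $\bZ-\varsigma$ is largest for $\varsigma=0$.
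Summing over $k_m,\dots,k_1$ in this order, we obtain
$$
\sum_\gamma e^{-2\pi^2|\gamma|^2}\le\prod_i\sum_{k\in\bZ}e^{-2\pi^2k^2/d_i^2}\le\prod_i(1+Cd_i^4)\le e^{C\varepsilon}.
$$
Hence $|e^{R_0}/a_0-1|\le e^{C\varepsilon}-1$, which proves part 2.
\end{proof}

\subsection{Farey functions}

Give $W$ the inner product $\beta\cE$, and put $\cG_0=\cG\cap W_0$.
We call a function \emph{cheap} if it lies in the span of sequences in $\cG$ of arbitrarily small cost.
Concatenating two sequences does not increase any $d_i$, so cheap functions form a vector space.

\begin{lem}\label{lem:Farey}
\begin{enumerate}
\item In the norm $\|\theta'\|_p$, the space $\bR\cG$ is dense in $W$, and $\bR\cG_0$ is dense in $W_0$.
\item Every $v\in\bZ^{s-1}$ is the vector of gap values of an element of $\cG$.
\item Every element of $\bR\cG_0$ is cheap.
\end{enumerate}
\end{lem}

\begin{proof}
Call a compact interval in $\Sigma$ \emph{monotone} if $\rho'$ has no zero on it.
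By (A3), we can approximate $\theta'$ in $L^p$ by smooth functions supported in the interiors of finitely many
monotone intervals, without changing the integral over any band.
On each of these intervals, the resulting function is a $C^2$ function of $\rho$.
Interpolate it linearly in $\rho$ on a fine grid of rational values.
The interpolant has the form required for $\cG$, except that $l_j,m_j$ are real.
The continuity conditions are linear equations with rational coefficients, so their real solutions are spanned by integer ones.
This proves part 1.

Let $a/q<a'/q'$ be consecutive Farey fractions, so that $a'q-aq'=1$.
Suppose that both lie in the image of a monotone interval.
The function $q\rho-a$ increases from $0$ to $1/q'$ as $\rho$ goes from $a/q$ to $a'/q'$.
Multiplying it by $\pm q'$ and adding an integer, we can join two consecutive integers inside any band.
This proves part 2.

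For part 3, first let $\psi\in\cG_0$ be supported in a monotone interval $I$.
We may assume that $\rho$ is rational at the endpoints of $I$.
A \emph{node of order $n$} is a point of $I$ where $\rho$ is a fraction with denominator at most $n$.
Let $n$ be so large that the endpoints of $I$ and the break points of $\psi$ are nodes.
For an interior node $t$ with denominator $q$, let $T_{t,n}$ be the function supported in $I$ which equals $1/q$ at $t$,
vanishes at the other nodes, and is linear in $\rho$ between nodes.
By the previous paragraph, $T_{t,n}\in\cG$. The span of these functions contains $\psi$.

The denominators of the two neighbors of $t$ lie in $(n-q,n]$, so their ratio is at most $q$.
Hence the lengths of the two halves of the support of $T_{t,n}$ have ratio at most $C_Iq$.
Now (E1) gives $\cE(T_{t,n})\le C_Iq^{-3/2}$, uniformly in $n$.

Fix $q_0$, and list first the functions $T_{t,n}$ with $q>q_0$. Let $\cV_n$ be their span.
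There are at most $q$ nodes with denominator $q$, so the cost of this list is at most
$C_I\sum_{q>q_0}q^{-2}\le C_I/q_0$.
Then append the remaining functions, whose number does not depend on $n$.
Each of them is congruent modulo $\cV_n$ to $T_{t,n_0}$, for a fixed large $n_0$.
The spaces $\cV_n$ increase with $n$.
Their union contains every continuous function supported in $I$ that is piecewise linear in $\rho$ with rational
break values and vanishes at the nodes of order $q_0$.
By (E2) and interpolation, the $\cE$-closure of this union contains $T_{t,n_0}$.
So the appended functions add $o(1)$ to the cost as $n\to\infty$.
Since $q_0$ is arbitrary, $\psi$ is cheap.

Now let $\psi\in\cG_0$ be arbitrary.
It is supported in finitely many compact subintervals of $\Sigma$, which contain finitely many zeros of $\rho'$.
By (E2) and interpolation, $\psi$ is an $\cE$-limit of linear combinations of the functions just treated.
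Take such a combination close to $\psi$, take a sequence of small cost whose span contains it, and append $\psi$.
The cost remains small.
\end{proof}

\subsection{Identification of the limit}

Put $\Lambda_N(F)=\log\EE e^{\beta Y_N(F)}$.
These functions are convex and nonnegative.
By Theorem \ref{thm:conc}, they are uniformly bounded on balls for $\|F'\|_p$, and hence uniformly Lipschitz on balls.
So every subsequence has a further subsequence along which $\Lambda_N(F)$ converges for all test functions $F$.
It suffices to prove the theorem along such a subsequence. We may also assume that $\EE v_N$ converges modulo $\bZ^{s-1}$.

The variables $Y_N(F)$ then converge jointly, with all moments, to centered variables $Y(F)$.
These are linear in $F$, and their $L^k$ norms are at most $C_k\|F'\|_p$. Define a continuous function on $W$ by
$$
R(\theta)=\log\EE e^{\beta Y(F_\theta)}-\frac\beta2\cE(\theta).
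$$

\begin{lem}\label{lem:R}
For $\theta\in W$, $\psi\in\cG$ and $\phi\in W_0$, we have
\begin{gather}
R(\theta+\psi)+R(\theta-\psi)=2R(\theta),\label{eq:second}\\
R(\theta+\phi)=R(\theta).\label{eq:inv}
\end{gather}
\end{lem}

\begin{proof}
By continuity and Lemma \ref{lem:Farey}, we may assume $\theta\in\bR\cG$ and $\phi\in\bR\cG_0$.
Let $F_{\theta,N}$ be the piecewise linear function with value $\sum_yg(x-y)\nabla\theta_N(y)$ at $x/N$.
Expanding the square in \eqref{eq:wt} gives
$$
\log\frac{Z(\theta)}{Z(0)}=\Lambda_N(F_{\theta,N})-\frac\beta2Q(\theta_N)+(\text{a linear function of }\theta).
$$
The difference $e(x)=F_{\theta,N}(x/N)-F_\theta(x/N)$ equals $N^{-1}\int\kappa(x,t)\theta'(t/N)\,dt$.
Since $\theta'$ is piecewise $C^1$, \eqref{eq:kappa} shows that $\|e\|_\infty$ and $\|\nabla e\|_1$, taken over $[0,N]$, are $O(N^{-1}\log N)$.
The first bound gives $Q(\theta_N)\to\cE(\theta)$.
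By the second, the piecewise linear function with values $e(x)$ at $x/N$ has a derivative of $L^p$ norm $O(N^{-1/p}\log N)$.
Hence $\Lambda_N(F_{\theta,N})-\Lambda_N(F_\theta)\to0$.
Now \eqref{eq:second} follows from Proposition \ref{prop:key}.

Thus Lemma \ref{lem:lattice} applies to $R(\theta+\cdot)$ on the span of any linearly independent finite sequence in $\cG$.
Since $\phi$ is cheap, part 2 of that lemma shows that $t\mapsto R(\theta+t\phi)$ is a uniform limit of affine functions on $\bR$.
It is therefore affine.
Next apply part 1 to $R$ itself, on a span that contains both $\theta$ and $\phi$.
There $R$ is linear up to a bounded function, so $R(\theta+t\phi)$ has the same slope as $R(t\phi)$.
This slope is $\beta\,\EE Y(F_\phi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
Suppose that $F$ is constant in a neighborhood of each closed band.
By (A2) and part 2 of Lemma \ref{lem:rigid}, the variable $S_N(F)-\int F\,d\theta_{v_N}$ is deterministic outside
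an event whose probability decays faster than any power of $N$.
In particular, each coordinate of $v_N-\EE v_N$ differs negligibly from some $Y_N(F)$.
So $v_N-\EE v_N$ converges, jointly with the $Y_N(F)$ and with all moments, to a random vector $v$.
This vector takes values in a fixed translate of $\bZ^{s-1}$. Put
$$
G(F)=Y(F)-\int F\,d\theta_v .
$$
Then $G(F)=0$ for the functions just considered. By continuity, $G(F)=0$ whenever $F$ is constant on each band.
Together with the orthogonality of $W_0$ and $W_1$, this gives
$$
Y(F_\phi)=G(F_\phi)\quad(\phi\in W_0),\qquad Y(F_\theta)=\cE(\theta,\theta_v)\quad(\theta\in W_1).
$$
For such $\phi$ and $\theta$, the identity \eqref{eq:inv} reads
$$
\EE\,e^{\beta G(F_\phi)+\beta\cE(\theta,\theta_v)}=e^{\beta\cE(\phi)/2}\;\EE\,e^{\beta\cE(\theta,\theta_v)} .
$$
Hence $G(F_\phi)$ is Gaussian with variance $\cE(\phi)/\beta$, and is independent of $v$.

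If $F$ is smooth, (E3) provides $\phi\in W_0$ such that $F-F_\phi$ is constant on each band.
Then $G(F)=G(F_\phi)$ and $\sigma^2(F)=\cE(\phi)$.
This proves parts 1 and 2 for smooth $F$, and they extend to all test functions by continuity.

For $k\in\bZ^{s-1}$, Lemma \ref{lem:Farey} gives $\theta_k\in\cG+W_0$.
By \eqref{eq:second} and \eqref{eq:inv}, Lemma \ref{lem:lattice} applies to $R$ on $W_1$,
with the lattice $\{\theta_k:k\in\bZ^{s-1}\}$ and with $\mu$ the law of $\theta_v$.
So the law of $v$ is $\exp(-\frac\beta2\cE(\theta_{v-c}))$ times a $\bZ^{s-1}$-periodic measure, for some $c$.
This periodic measure lives on one translate of $\bZ^{s-1}$, so it is a multiple of counting measure.
Part 3 follows, because weak convergence of probability measures on $\bZ^{s-1}$ implies convergence in total variation.
\end{proof}

\section{An example and open problems}

\subsection{The $\beta$-Plancherel measure}

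\begin{proof}[Proof of Corollary \ref{cor:Kerov}]
The weights \eqref{eq:Planch} are summable, since $f^\lambda\le\sqrt{|\lambda|!}$.
By the hook formula, adding a new first row of length $m$ multiplies the weight by at most $(\tau^m/m!)^\beta$.
Hence $\PP_\tau(\lambda_1=m)\le(\tau^m/m!)^\beta$, and the same holds for the first column.
We may therefore condition $\lambda$ to fit in the square of side $n=\lceil3\tau\rceil$.
This changes the laws and the means of our variables by $o(1)$.

Put $N=2n$ and $x_i=\lambda_i+n-i$ for $1\le i\le n$.
Frobenius' formula $f^\lambda/|\lambda|!=\prod_{i<j}(x_i-x_j)/\prod_ix_i!$ gives \eqref{eq:gas} with $U_N(x)=\log x!-x\log\tau$.
Let $V(t)=t\log(6t)-t$ and $\Sigma=(\frac16,\frac56)$. Define
$$
\rho(t)=\frac1\pi\arccos\frac{6t-3}2\qquad(t\in\Sigma),
$$
with $\rho=1$ on $[0,\frac16]$ and $\rho=0$ on $[\frac56,1]$.
Then (A1) follows from Stirling's formula, and (A3) is clear.

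To check (A2), define $y(z)$ by $y+1/y=6z-3$ and $|y|\ge1$.
Comparing imaginary parts on the real line and values at infinity gives $\int\rho(t)(z-t)^{-1}dt=\log(6z/y(z))$.
Hence $\zeta'(t)=\log|y(t)|$, which vanishes on $\overline\Sigma$ and is positive outside. This proves (A2).

The $k$-th variable of the corollary is $S_N(F^{(N)})$ plus a constant, where $F^{(N)}$ is piecewise linear and
$$
F^{(N)}\Bigl(\frac xN\Bigr)-F^{(N)}\Bigl(\frac{x-1}N\Bigr)=\frac1\tau\,\varphi_k\Bigl(\frac{x-n}\tau\Bigr).
$$
The derivative of $F^{(N)}$ converges uniformly to that of the polynomial $F$ given by
$F(\frac12+\frac13\cos\vartheta)=\frac2k\cos k\vartheta$.
By Theorem \ref{thm:conc}, we may replace $F^{(N)}$ by $F$.
Theorem \ref{thm:CLT} and \eqref{eq:var} now give the result.
\end{proof}

\subsection{Open questions}

\begin{enumerate}
\item Corollary \ref{cor:Kerov} concerns the Poissonized measure.
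We expect the same limit for $k\ge2$ when $|\lambda|$ is fixed, but we have not proved it.
\item Our statistics are centered by their means.
We have not identified the terms of order one in $\EE S_N(F)$ and $c_N$.
They should involve the free energy per site of the homogeneous lattice gas.
\item Can the condition on $\rho'$ in (A3) be replaced by a weaker one that allows $\rho$ to be an irrational constant on an interval?
Our method gives no shifts supported in such an interval.
\end{enumerate}

\end{document}
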